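\documentclass[12pt,a4paper]{article}
\usepackage[hmargin=2.5cm, vmargin=2cm, includefoot]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\inv}{^{-1}}
\newcommand{\hY}{\widehat Y}
\newcommand{\CAT}{\mathsf{CAT}(0)}
\DeclareMathOperator{\LF}{Rad_{\mathscr{LF}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Amenable subgroups of totally disconnected groups quasi-isometric to Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
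Let $G$ be a totally disconnected locally compact group which is quasi-isometric to a Hadamard space $X$. We assume that one compact open subgroup of $G$ acts on $X$ by isometries, compatibly with the quasi-isometry; this is no restriction when $G$ is discrete. We prove that the closed amenable subgroups of $G$ are exactly those which are virtually nilpotent modulo an open, normal, topologically locally finite subgroup. When all of $G$ acts by isometries, the quotient is virtually $\Z^r$. The space $X$ need not be locally compact, and it may be replaced by any barycentric metric space.
\end{abstract}

\section{Introduction}

Amenability is an analytic property, and in general it says little about the algebraic structure of a group. Non-positive curvature changes this. Call a subgroup of a locally compact group \textbf{topologically locally finite} if each of its finite subsets lies in a compact subgroup. Every locally compact group $H$ has a largest normal subgroup of this kind, its \textbf{LF-radical} $\LF(H)$. Let $G$ be a totally disconnected group with a continuous, proper and cocompact isometric action on a locally compact Hadamard space. P.-E.~Caprace proved that a closed subgroup $H<G$ is amenable precisely when $\LF(H)$ is open and $H/\LF(H)$ is virtually abelian \cite[Th.~1.1]{Cap}. The discrete case is due to S.~Adams and W.~Ballmann \cite{AB}.

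These proofs rest on the action of $H$ on the visual boundary. A quasi-isometry need not act on that boundary \cite{CK}, so they give no information on a group which merely has the large-scale geometry of a Hadamard space. The aim of this paper is to show that the structure of amenable subgroups is nevertheless governed by the large-scale geometry.

\medskip
Following K.-T.~Sturm \cite{Stu}, a metric space $X$ is called \textbf{barycentric} if it is equipped with a map $\beta$ from the Radon probability measures with finite first moment to $X$, such that $\beta(\delta_x)=x$ and $\beta$ is $1$--Lipschitz for the Wasserstein distance $W_1$. An \textbf{automorphism} of $X$ is an isometry which commutes with $\beta$. Every Hadamard space is barycentric, and all its isometries are automorphisms. More generally, every complete metric space with a conical bicombing is barycentric; this includes complete Busemann spaces and injective spaces (see \cite[\S2.2]{Bas} and the references there). Compactly generated groups will be given a word metric. Our main result is the following.

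\begin{thm}\label{thm:main}
Let $G$ be a compactly generated, totally disconnected, locally compact group and $f: G\to X$ be a quasi-isometry to a barycentric space, for instance a Hadamard space. Assume that some compact open subgroup $U<G$ acts on $X$ by automorphisms, in such a way that
$$\sup_{u\in U,\ g\in G} d\big(f(ug),u.f(g)\big)<\infty.$$
Then a closed subgroup $H<G$ is amenable if and only if $\LF(H)$ is open in $H$ and $H/\LF(H)$ is virtually nilpotent. The Hirsch length of this quotient is bounded independently of $H$.
\end{thm}

The subgroup $U$ may be arbitrarily small, and no element outside $U$ is required to act on $X$. When the whole group does act, the conclusion can be sharpened.

\begin{thm}\label{thm:iso}
Let $G$ be a totally disconnected locally compact group acting continuously by automorphisms on a barycentric space $X$. Assume that the action is metrically proper and cobounded. Then a closed subgroup $H<G$ is amenable if and only if $\LF(H)$ is open in $H$ and $H/\LF(H)$ has a finite index subgroup isomorphic to $\Z^r$ for some $r\geq0$.
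\end{thm}

Theorem~\ref{thm:iso} contains Caprace's theorem. It adds that the quotient is finitely generated, and it requires neither local compactness of $X$ nor the $\CAT$ inequality.

For a discrete group one takes $U=\{1\}$ in Theorem~\ref{thm:main}, and the hypothesis becomes invariant under quasi-isometry.

\begin{cor}\label{cor:discrete}
Let $\Gamma$ be a finitely generated group quasi-isometric to a $\CAT$ space. Then every finitely generated amenable subgroup of $\Gamma$ is virtually nilpotent, and it is virtually abelian if it is undistorted. In particular, if $\Gamma$ is amenable, then it is virtually abelian.
\end{cor}

\begin{cor}\label{cor:simple}
Let $G$ be as in Theorem~\ref{thm:main}. No closed amenable subgroup of $G$ contains an infinite finitely generated simple group.
\end{cor}

We do not know whether `nilpotent' can be replaced by `abelian' in Theorem~\ref{thm:main}, nor whether the assumption on $U$ can be dropped when $G$ is not discrete.

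\medskip
Caprace's theorem has been extended in two other directions. Caprace and A.~Lytchak treated $\CAT$ cell complexes with finitely many types of cells \cite{CL}. Caprace and N.~Monod described the amenable subgroups of the full isometry group of a proper cocompact $\CAT$ space, which may have a non-trivial identity component \cite{CM}. We also mention the recent proof that torsion subgroups of $\CAT$ groups are finite \cite{HIJKW}. All these results concern isometric actions, and none of them is used here. Groups which are quasi-isometric to a Hadamard space but act geometrically on none are common. Uniform lattices in $\widetilde{\mathrm{SL}}_2(\R)$ and certain graph manifold groups \cite{KL} are examples.

The proof of Theorem~\ref{thm:main} uses no boundary. In Sect.~\ref{sect:measures}, amenability and convexity give almost invariant measures whose supports have polynomially bounded radius. In Sect.~\ref{sect:simplices}, we show that some point is covered with definite probability by a random simplex spanned by such a measure. This is a coarse version of the selection theorems of I.~B\'ar\'any \cite{Bar} and M.~Gromov \cite{Gro10}; see \cite{HH} for related overlap theorems with values in simplicial complexes. The points which are often covered form an almost invariant set of polynomial size. Shearer's entropy inequality then shows that a ball of $H$ acts on this set in only polynomially many ways. The kernels of these partial actions are compact but not normal. In Sect.~\ref{sect:chains} we prove that they lie in $\LF(H)$, after which Gromov's polynomial growth theorem applies.

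\section{On barycentric spaces and equivariant combings}\label{sect:prelim}

We shall use the following facts on a locally compact group $H$, for which we refer to \cite{Pla} and \cite[\S2]{Cap}. The subgroup $\LF(H)$ is closed and amenable, and $H/\LF(H)$ has trivial LF-radical. In particular, the `if' parts of Theorems~\ref{thm:main} and~\ref{thm:iso} hold.

In a barycentric space $X$, the point $\beta(\mu)$ lies in every closed ball which contains $\supp\mu$. Put $\sigma(x,y,t)=\beta\big((1-t)\delta_x+t\delta_y\big)$. Then $t\mapsto\sigma(x,y,t)$ is a constant speed geodesic from $x$ to $y$, and
\begin{equation}\label{eq:conical}
d\big(\sigma(x,y,t),\sigma(x',y',t)\big)\leq(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}

From now on $G$, $U$, $X$ and $f$ are as in Theorem~\ref{thm:main}. Let $Y=G/U$ be the vertex set of a Cayley--Abels graph of $G$, with its graph metric and base vertex $o=U$ (see \cite[\S2.E]{CH}). This graph is connected and of bounded degree. The group $G$ acts on it transitively with compact open stabilizers, and the projection $G\to Y$ is a quasi-isometry. We may therefore view $f$ as a quasi-isometry $Y\to X$, which is $U$--equivariant up to a bounded error. We rescale $X$ so that each of its points is at distance less than $1/2$ from $f(Y)$, and we set
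$$M=\max_{x\in X}\ \big|\{y\in Y \mid d(x,f(y))<1\}\big|<\infty.$$
The letter $C$ stands for positive constants which depend only on these data and may change from line to line. We write $B(y,R)$ for closed balls in $Y$.

\begin{lem}\label{lem:combing}
There is a map $\kappa: Y\times Y\times[0,1]\to Y$ such that, for all $x,y,y'\in Y$, $t,t'\in[0,1]$ and $g\in G$, we have:
\begin{itemize}
\item[(i)] $\kappa(x,y,0)=x$ and $\kappa(x,y,1)=y$;
\item[(ii)] $d\big(\kappa(x,y,t),\kappa(x,y',t')\big)\leq C\big(d(y,y')+|t-t'|\,d(x,y)+1\big)$;
\item[(iii)] $d\big(g.\kappa(x,y,t),\kappa(g.x,g.y,t)\big)\leq C$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\bar f:X\to Y$ be a quasi-inverse of $f$. It is also $U$--equivariant up to a bounded error. Set $\kappa(o,y,t)=\bar f\big(\sigma(f(o),f(y),t)\big)$ for $0<t<1$, and use (i) as the definition for $t=0,1$. By \eqref{eq:conical}, assertion (ii) holds for $x=o$, and (iii) holds for $x=o$ and $g\in U$.

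For each $x\in Y$ choose $g_x\in G$ with $g_x.o=x$, taking $g_o=1$, and put $\kappa(x,y,t)=g_x.\kappa(o,g_x\inv.y,t)$. Then (i) and (ii) hold for all $x$. So does (iii), because $gg_x\in g_{g.x}U$.
\end{proof}

This lemma is the only place where the action of $U$ on $X$ enters the proof of Theorem~\ref{thm:main}.

\section{On almost invariant measures of controlled radius}\label{sect:measures}

We denote by $\|\cdot\|$ the total variation norm, which for measures on $Y$ is the $\ell^1$--norm. Given $S\subset G$, a probability measure $\nu$ on $Y$ is called \textbf{$(S,\eps)$--invariant} if $\|s.\nu-\nu\|\leq\eps$ for all $s\in S$.

The next lemma is a quantitative form of G.~Yu's property~A \cite{Yu}. For cocompact Hadamard spaces, property~A was recently established in \cite{Lin}. We need polynomial bounds in barycentric spaces, so we include a proof.

\begin{lem}\label{lem:A}
Let $A\subset Y$ be finite and $\rho\geq1$ be an integer. There are probability measures $(a_y)_{y\in A}$ on $Y$ such that $\supp a_y\subset B(y,C\rho)$ and $\|a_y-a_{y'}\|\leq C\,d(y,y')/\sqrt\rho$.
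\end{lem}
\begin{proof}
For $x\in X$, the function $v\mapsto\max\{0,1-d(x,f(v))\}$ on $Y$ has at most $M$ non-zero values, and one of them exceeds $1/2$. Let $\psi_x\in\ell^2(Y)$ be its normalization to a unit vector. The map $x\mapsto\psi_x$ is $C$--Lipschitz.

Choose an integer $n>\rho$ with $d(f(o),f(y))\leq n$ for all $y\in A$. To each $y\in A$ we attach a Markov chain $v_n,v_{n-1},\dots,v_\rho$ in $Y$. It starts at $v_n=o$. Given $v_k$, the vertex $v_{k-1}$ has law $\psi_x^2$, where $x=\sigma(f(v_k),f(y),2/k)$. If $d(f(v_k),f(y))\leq k$, then
$$d(f(v_{k-1}),f(y))\leq 1+(1-2/k)\,k=k-1.$$
Hence $d(f(v_\rho),f(y))\leq\rho$. The law $a_y$ of $v_\rho$ is therefore supported in $B(y,C\rho)$.

Let $\pi_y$ be the law of the whole chain, and let $y'\in A$ be distinct from $y$. By \eqref{eq:conical}, for each value of $v_k$, the points $x$ and $x'$ attached to $y$ and $y'$ are at distance at most $C\,d(y,y')/k$. Thus $\langle\psi_x,\psi_{x'}\rangle\geq1-\eta_k$, where $\eta_k=C\,d(y,y')^2/k^2$. Summing successively over $v_\rho,v_{\rho+1},\dots,v_{n-1}$, we get
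$$\langle\sqrt{\pi_y},\sqrt{\pi_{y'}}\rangle\geq\prod_{k=\rho+1}^n\max\{0,1-\eta_k\}\geq1-\sum_{k>\rho}\eta_k\geq1-C\,d(y,y')^2/\rho.$$
The conclusion follows, since $\|a_y-a_{y'}\|\leq\|\pi_y-\pi_{y'}\|\leq2\,\|\sqrt{\pi_y}-\sqrt{\pi_{y'}}\|_2$.
\end{proof}

We now average over an amenable group, in the manner of P.~Nowak \cite{Now}.

\begin{prop}\label{prop:measure}
Let $H<G$ be a closed amenable subgroup and $S\subset H$ be a compact set with $S.o\subset B(o,L)$, where $L\geq1$. For each $\eps\in(0,1]$, there is an $(S,\eps)$--invariant probability measure supported in $B(o,CL^2/\eps^2)$.
\end{prop}
\begin{proof}
We may assume that $1\in S$. By Reiter's condition \cite[Th.~G.3.1]{BHV}, there is a compactly supported probability measure $m$ on $H$ with $\|s.m-m\|\leq\eps/2$ for all $s\in S$. Apply Lemma~\ref{lem:A} to the finite set $A=(S\cdot\supp m)\inv S.o$, and put
$$\nu=\int h.a_{h\inv.o}\;dm(h).$$
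This measure is supported in $B(o,C\rho)$. For $s\in S$ we have $s.\nu=\int h.a_{h\inv s.o}\,d(s.m)(h)$. Hence $\|s.\nu-\nu\|\leq\eps/2+CL/\sqrt\rho$, and it suffices to take $\rho$ of the order of $L^2/\eps^2$.
\end{proof}

\section{Random simplices: the sets $\Sigma(\omega)$}\label{sect:simplices}

\subsection{Equivariant simplices}

Let $1\leq k\leq M$. For $\omega=(y_1,\dots,y_k)\in Y^k$ and $t=(t_1,\dots,t_{k-1})\in[0,1]^{k-1}$, define $P(\omega;t)\in Y$ by iterated coning: it is $y_1$ if $k=1$, and otherwise
$$P(\omega;t)=\kappa\big(y_1,\,P(y_2,\dots,y_k;t_2,\dots,t_{k-1}),\,t_1\big).$$
Suppose that the entries of $\omega$ form a set of diameter at most $R$, where $R\geq1$. By Lemma~\ref{lem:combing} and induction on $k$, we have
\begin{gather}
d(P(\omega;t),y_1)\leq CR,\qquad d(P(\omega;t),P(\omega;t'))\leq C\big(R\,\|t-t'\|_\infty+1\big),\label{eq:P1}\\
d(g.P(\omega;t),P(g.\omega;t))\leq C\qquad(g\in G).\label{eq:P2}
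\end{gather}

To obtain exact equivariance, we replace vertices by bounded sets of vertices. Put
$$\widehat P(\omega;t)=\{g\inv.P(g.\omega;t)\mid g\in G\}.$$
This set contains $P(\omega;t)$, and $\widehat P(g.\omega;t)=g.\widehat P(\omega;t)$ for all $g\in G$. By \eqref{eq:P2}, its diameter is at most a constant $C_*$. Let $\hY$ be the collection of all non-empty subsets of $Y$ of diameter at most $C_*$. Each element of $\hY$ has at most $C$ vertices, and each vertex belongs to at most $C$ elements of $\hY$. The group $G$ acts on $\hY$ with compact open stabilizers.

For $\omega\in Y^M$, we define $\Sigma(\omega)\subset\hY$ to be the set of all $\widehat P(\omega';t)$, where $\omega'$ is a tuple of length at most $M$ whose entries are among those of $\omega$, and $t$ is arbitrary.

\begin{lem}\label{lem:Sigma}
Let $\omega\in Y^M$ and $g,g'\in G$. We have the following:
\begin{itemize}
\item[(i)] $\Sigma(g.\omega)=g.\Sigma(\omega)$.
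\item[(ii)] If $g.\omega=g'.\omega$, then $g.z=g'.z$ for all $z\in\Sigma(\omega)$.
\item[(iii)] If the entries of $\omega$ lie in $B(o,R)$ with $R\geq1$, then $\Sigma(\omega)$ has at most $CR^M$ elements, and each of them is contained in $B(o,CR)$.
\end{itemize}
\end{lem}
\begin{proof}
Assertions (i) and (ii) follow from the equivariance of $\widehat P(\,\cdot\,;t)$. For (iii), cut $[0,1]^{k-1}$ into at most $CR^{k-1}$ cubes of side at most $1/R$. By \eqref{eq:P1}, the map $P(\omega';\cdot)$ takes at most $C$ values on each cube, all in $B(o,CR)$.
\end{proof}

\subsection{A selection theorem}

Given a finitely supported probability measure $\nu$ on $Y$ and $z\in\hY$, we set
$$p_\nu(z)=\nu^{\otimes M}\{\omega\in Y^M\mid z\in\Sigma(\omega)\}.$$
We shall use the Lov\'asz local lemma in the following form \cite[Cor.~5.1.2]{AS}. Consider finitely many events, each of which is mutually independent of all the others with at most $D$ exceptions. If each event has probability at most $1/(e(D+1))$, then with positive probability none of them occurs.

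\begin{prop}\label{prop:selection}
There is a constant $c\in(0,1]$ such that, for every finitely supported probability measure $\nu$ on $Y$, some $z\in\hY$ satisfies $p_\nu(z)\geq c$.
\end{prop}
\begin{proof}
Fix a total order on $\supp\nu$. Let $\Delta$ be the simplex of probability measures on $\supp\nu$, and let $\Delta_M$ be the union of its faces with at most $M$ vertices.

We first define a map $\Phi:\Delta_M\to Y$, by induction on the size of the support. Set $\Phi(\delta_y)=y$. If $\lambda\in\Delta_M$ is not a vertex, let $y$ be the least element of its support, write $\lambda=(1-t)\delta_y+t\lambda'$ with $\lambda'(y)=0$, and set
$$\Phi(\lambda)=\kappa(y,\Phi(\lambda'),t).$$
Thus $\Phi(\lambda)$ is of the form $P(\omega';t')$, where $\omega'$ lists the support of $\lambda$. By Lemma~\ref{lem:combing}(i), the displayed formula remains valid on the whole of any closed face of $\Delta_M$ with least vertex $y$.

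We claim that each $\lambda\in\Delta_M$ has a neighborhood in $\Delta_M$ which $\Phi$ maps into $B(\Phi(\lambda),C)$. It is enough to check this within each closed face, by induction on the dimension. Near a point with $t>0$, both $t$ and $\lambda'$ vary continuously, and Lemma~\ref{lem:combing}(ii) applies because $\Phi$ is bounded. Near the vertex $\delta_y$, the same assertion bounds $d(\Phi(\lambda),y)$ by $C\big(t\,d(y,\Phi(\lambda'))+1\big)$, and $t$ is close to $0$. This proves the claim. The size of the neighborhood depends on $\nu$, but $C$ does not.

We may thus cover $\Delta$ by $\Delta\setminus\Delta_M$ and finitely many open sets $O_i$, with points $\lambda_i\in O_i\cap\Delta_M$, such that $\Phi(O_i\cap\Delta_M)\subset B(\Phi(\lambda_i),C)$. Take a subordinate partition of unity, consisting of a function $\varphi_0$ for the first set and functions $\varphi_i$ for the others. Put
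$$\Psi(\lambda)=\beta\Big(\varphi_0(\lambda)\,\delta_{f(o)}+\sum_i\varphi_i(\lambda)\,\delta_{f(\Phi(\lambda_i))}\Big).$$
The map $\Psi:\Delta\to X$ is continuous, and
\begin{equation}\label{eq:Psi}
d\big(\Psi(\lambda),f(\Phi(\lambda))\big)\leq C\qquad\text{for all }\lambda\in\Delta_M.
\end{equation}

Choose a finite set $V\subset Y$ such that the open balls of radius $1/2$ about the points of $f(V)$ cover the compact set $\Psi(\Delta)$. Let $(\theta_v)_{v\in V}$ be a partition of unity on $\Psi(\Delta)$ subordinate to this cover. For $v\in V$, the set $V_v=\{w\in V\mid d(f(v),f(w))<1\}$ has at most $M$ elements.

Now let $(\xi_v)_{v\in V}$ be independent random vertices of law $\nu$. Whatever their values, Brouwer's theorem gives a fixed point $\lambda$ of the continuous map
$$\Delta\to\Delta:\ \lambda\mapsto\sum_{v\in V}\theta_v(\Psi(\lambda))\,\delta_{\xi_v}.$$
Pick $v$ with $\theta_v(\Psi(\lambda))>0$. Every $w$ with $\theta_w(\Psi(\lambda))>0$ lies in $V_v$, so $\lambda$ is supported in $\{\xi_w\mid w\in V_v\}$. In particular $\lambda\in\Delta_M$, and \eqref{eq:Psi} gives $d(\Phi(\lambda),v)\leq C_1$ for a constant $C_1$ independent of $\nu$.

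Let $E_v$ be the event that $B(v,C_1)$ contains a vertex $P(\omega';t)$, where $\omega'$ is a tuple of length at most $M$ with entries in $\{\xi_w\mid w\in V_v\}$. We have just shown that at least one of the events $E_v$ always occurs. The event $E_v$ depends only on $(\xi_w)_{w\in V_v}$, and $V_v$ meets $V_{v'}$ for at most $M^2$ vertices $v'$, including $v$. By the local lemma, some $E_v$ has probability greater than $1/(eM^2)$. With at least this $\nu^{\otimes M}$--probability, the set $\Sigma(\omega)$ therefore contains an element of $\hY$ which meets $B(v,C_1)$. There are at most $C$ such elements, and the result follows.
\end{proof}

\begin{cor}\label{cor:popular}
Let $S\subset G$ be a symmetric set containing $1$, and let $n,R\geq1$ be integers. Let $\nu$ be an $(S,\frac c{2Mn})$--invariant probability measure supported in $B(o,R)$. Then the set
$$Z_\nu=\{z\in\hY\mid p_\nu(z)\geq c/2\}$$
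has at most $CR^M$ elements, each contained in $B(o,CR)$. Moreover $S^n.z\subset Z_\nu$ for some $z\in\hY$.
\end{cor}
\begin{proof}
The sum $\sum_zp_\nu(z)$ is the expected cardinality of $\Sigma(\omega)$, so the first assertion follows from Lemma~\ref{lem:Sigma}(iii). By Lemma~\ref{lem:Sigma}(i), for $s\in S$ and $z\in\hY$ we have
$$p_\nu(s.z)=p_{s\inv.\nu}(z)\geq p_\nu(z)-M\,\|s\inv.\nu-\nu\|\geq p_\nu(z)-\frac c{2n}.$$
Hence the element $z$ given by Proposition~\ref{prop:selection} has the required property.
\end{proof}

\subsection{Counting partial actions}

Corollary~\ref{cor:popular} yields points with small orbits. Since stabilizers in $G$ can be large, we need more, namely a bound on the number of maps which a ball of $H$ induces on such an orbit. It will be important that the exponent below does not depend on $S$.

\begin{prop}\label{prop:count}
There is an integer $q\geq1$ with the following property. Let $H<G$ be a closed amenable subgroup and $S\subset H$ be a compact symmetric set containing $1$. Let $N\geq2$ be an integer such that $S.o\subset B(o,N)$. Then there is $z\in\hY$, contained in $B(o,N^q)$, such that the elements of $S^N$ induce at most $N^q$ distinct maps $S^N.z\to\hY$.
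\end{prop}
\begin{proof}
We apply Corollary~\ref{cor:popular} twice. The first application produces an almost invariant measure whose support consists of vertices with small orbits.

Let $n\geq N$ be an integer, to be chosen in a moment. Proposition~\ref{prop:measure} gives an $(S,\frac c{4Mn})$--invariant measure supported in $B(o,Cn^4)$. Corollary~\ref{cor:popular} then provides $z_0\in\hY$ such that the vertices of the elements of $S^{2n}.z_0$ are at most $Cn^{4M}$ in number and lie in $B(o,Cn^4)$. Pick $y_0\in z_0$. For some integer $q_1$ independent of $H$, $S$, $N$ and $n$, we obtain
\begin{equation}\label{eq:orbit}
|S^{2n}.y_0|\leq n^{q_1}\qquad\text{and}\qquad S^{2n}.y_0\subset B(o,n^{q_1}).
\end{equation}
Hence there is $j<n$ with $|S^{j+1}.y_0|\leq n^{q_1/n}\,|S^j.y_0|$. The uniform measure $\nu$ on $S^j.y_0$ is $(S,\eps)$--invariant for $\eps=2(n^{q_1/n}-1)\leq C/\sqrt n$. We now take $n=C_2N^2$, where the constant $C_2$ is so large that $\eps\leq\frac c{2MN}$.

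Apply Corollary~\ref{cor:popular} to $\nu$. We get $z\in\hY$, contained in $B(o,Cn^{q_1})$, with $S^N.z\subset Z_\nu$. Let $\mathcal M$ be the finite set of maps $Z_\nu\to\hY$ induced by elements of $S^N$, and let $\phi$ be a uniform random element of $\mathcal M$. Let $\omega\in(\supp\nu)^M$. By \eqref{eq:orbit}, the tuple $g.\omega$ takes at most $n^{q_1M}$ values as $g$ runs over $S^N$. By Lemma~\ref{lem:Sigma}(ii), the same bound holds for the restriction of $\phi$ to $Z_\nu\cap\Sigma(\omega)$.

We conclude by the argument of Shearer's inequality \cite{CGFS}. Enumerate $Z_\nu$ as $z_1,z_2,\dots$, and let $e_i$ be the conditional Shannon entropy of $\phi(z_i)$ given $\phi(z_1),\dots,\phi(z_{i-1})$. Then $\sum_ie_i=\log|\mathcal M|$. By the chain rule, and since conditioning does not increase entropy, we have
$$\sum_{i:\,z_i\in\Sigma(\omega)}e_i\ \leq\ \Ent\big(\phi|_{Z_\nu\cap\Sigma(\omega)}\big)\ \leq\ q_1M\log n.$$
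Integrate over $\omega$ with respect to $\nu^{\otimes M}$. As $p_\nu(z_i)\geq c/2$ for all $i$, we get $\frac c2\log|\mathcal M|\leq q_1M\log n$. Since $n=C_2N^2$ and $N\geq2$, the proposition follows.
\end{proof}

\section{On chains of compact subgroups}\label{sect:chains}

In this section $H<G$ is a closed amenable subgroup, generated by a compact symmetric set $S$ containing $1$. An \textbf{$S$--chain of length $N$} is a sequence $F_0\leq F_1\leq\dots\leq F_N$ of compact subgroups of $H$ such that
$$sF_is\inv\subset F_{i+1}\quad(s\in S,\ 0\leq i<N)\qquad\text{and}\qquad F_N.o\subset B(o,N^{q+1}).$$
Thus a chain controls the conjugates of $F_0$ by elements of length at most $N$. The next lemma shows that a long chain controls all conjugates.

\begin{lem}\label{lem:chain}
There is an integer $N_0$ such that the first term of every $S$--chain of length at least $N_0$ is contained in $\LF(H)$.
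\end{lem}
\begin{proof}
Choose $N_0\geq3$ such that $S.o\subset B(o,N_0)$ and $2^N>(3N^{q+1})^q$ for all $N\geq N_0$. Let $(F_i)$ be an $S$--chain of length $N\geq N_0$, and put $N'=3N^{q+1}$. We shall construct an $S$--chain $(F'_j)$ of length $N'$ with $F_0\leq F'_0$.

Write $F=F_N$ and $T=FSF$. The set $T$ is compact and symmetric, it contains $F$ and $S$, and $T.o\subset B(o,N')$. Let $z\in\hY$ be given by Proposition~\ref{prop:count} for $T$ and $N'$. For $0\leq j\leq N'$, put $Z_j=T^jF.z$, so that $Z_j=T^j.z$ when $j\geq1$. These finite sets are increasing and $F$--invariant, and $S.Z_j\subset Z_{j+1}$. Let $K_j$ be the subgroup of $H$ which fixes every element of $Z_j$. The groups $K_j$ are compact, decreasing and normalized by $F$, and
$$sK_{j+1}s\inv\subset K_j\qquad(s\in S).$$

The image of $F$ in the symmetric group of $Z_{N'}$ has order at most $(N')^q$, which is less than $2^N$. The images of $F_0,\dots,F_N$ form an increasing sequence of subgroups, and each strict inclusion at least doubles the order. Hence two consecutive images coincide: there is $i<N$ with
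$$F_{i+1}\subset F_iK_{N'}.$$
Define $F'_j=F_iK_{N'-j}$ for $0\leq j\leq N'$. This is an increasing sequence of compact subgroups, and $F_0\leq F'_0$. For $s\in S$ and $j<N'$, we have
$$sF'_js\inv\subset F_{i+1}K_{N'-j-1}\subset F_iK_{N'}K_{N'-j-1}=F'_{j+1}.$$
Finally, $K_0$ stabilizes the set $z\subset B(o,(N')^q)$, so it moves $o$ by at most $2(N')^q$. Thus $F'_{N'}=F_iK_0$ moves $o$ by at most $N'+2(N')^q\leq(N')^{q+1}$, and $(F'_j)$ is an $S$--chain.

Repeating the construction, we find arbitrarily long $S$--chains whose first term contains $F_0$. For each $k$, the conjugates $gF_0g\inv$ with $g\in S^k$ therefore lie in a common compact subgroup. So the normal closure of $F_0$ in $H$ is topologically locally finite.
\end{proof}

\begin{prop}\label{prop:cg}
The subgroup $\LF(H)$ is open in $H$, and $H/\LF(H)$ is a finitely generated virtually nilpotent group of Hirsch length at most $q$.
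\end{prop}
\begin{proof}
Let $N\geq N_0$, and let $z$ be given by Proposition~\ref{prop:count} for $S$ and $N$. Let $K_j$ be the subgroup of $H$ which fixes every element of $S^j.z$. As above, we have $sK_{j+1}s\inv\subset K_j$ for $s\in S$, and $K_0$ moves $o$ by at most $2N^q$. Hence $K_N\leq K_{N-1}\leq\dots\leq K_0$ is an $S$--chain of length $N$. By Lemma~\ref{lem:chain}, the open subgroup $K_N$ is contained in $\LF(H)$.

The set $S^N$ meets at most $N^q$ left cosets of $K_N$, so its image in $H/\LF(H)$ has at most $N^q$ elements. This holds for all $N\geq N_0$. By Gromov's theorem \cite{Gro81}, the quotient is virtually nilpotent. Its Hirsch length is at most its degree of growth, by the Bass--Guivarc'h formula \cite[Ch.~4]{Man}.
\end{proof}

\section{The structure of amenable subgroups}

\subsection{The general case}

It remains to remove the assumption of compact generation. We use the following fact \cite[Th.~9.8]{Man}. A finitely generated virtually nilpotent group of Hirsch length at most $q$, with no non-trivial finite normal subgroup, has a torsion-free nilpotent subgroup whose index is at most a number $I$ depending only on $q$.

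\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $H<G$ be closed and amenable. It is the directed union of its compactly generated open subgroups $J$. Proposition~\ref{prop:cg} applies to each of them. Put $Q_J=J/\LF(J)$, and let $h(J)\leq q$ be its Hirsch length. The group $Q_J$ has no non-trivial finite normal subgroup.

If $J\leq J'$, then $J\cap\LF(J')\leq\LF(J)$. So the image of $J$ in $Q_{J'}$ maps onto $Q_J$, and $h(J)\leq h(J')$. Fix $J_0$ with $h(J_0)$ maximal, and let $J_0\leq J\leq J'$. The image of $J$ in $Q_{J'}$ has full Hirsch length, hence finite index. The image of $\LF(J)$ in $Q_{J'}$ is a torsion subgroup, hence is finite, and it is normalized by the image of $J$. Its conjugates thus form a finite normal set of torsion elements. By Dicman's lemma they generate a finite normal subgroup, which must be trivial. Therefore $\LF(J)=J\cap\LF(J')$.

It follows that the union $\Lambda$ of the groups $\LF(J)$, for $J\geq J_0$, is an open, normal, topologically locally finite subgroup of $H$. We have $\Lambda=\LF(H)$, because $J\cap\LF(H)\leq\LF(J)$ for each $J$. Moreover $H/\Lambda$ is the directed union of the groups $Q_J$ with $J\geq J_0$.

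In each such $Q_J$, consider the torsion-free nilpotent subgroups of index at most $I$. They form a finite non-empty set, and all of them have class at most $q$. Under intersection these sets form an inverse system, whose limit is non-empty. An element of the limit defines a torsion-free nilpotent subgroup of index at most $I$ in $H/\Lambda$. Its Hirsch length is at most $q$. The converse implication was noted in Sect.~\ref{sect:prelim}.
\end{proof}

\begin{remark}
Transitivity of $G$ on $Y$ was used only to construct $\kappa$. The conclusion of Theorem~\ref{thm:main} therefore holds whenever $G$ acts continuously and properly on a connected graph of bounded degree which is quasi-isometric to a barycentric space and admits a map $\kappa$ as in Lemma~\ref{lem:combing}.
\end{remark}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:discrete}}]
Replace the $\CAT$ space by its completion $X$, and take $G=\Gamma$ and $U=\{1\}$. The action of $\Gamma$ on $Y$ is free, so the stabilizers of elements of $\hY$ have order at most $C$. Let $S$ be a finite symmetric set containing $1$ which generates an amenable subgroup $H$. Proposition~\ref{prop:count} gives $|S^N|\leq CN^q$ for all large $N$. Hence $H$ is virtually nilpotent \cite{Gro81}.

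If $H$ is undistorted, then the Mal'cev completion of a torsion-free nilpotent subgroup of finite index embeds quasi-isometrically in $X$. By a theorem of S.~Pauls \cite{Pau}, a simply connected nilpotent Lie group which embeds quasi-isometrically in a $\CAT$ space is abelian.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:simple}}]
Let $\Gamma$ be a finitely generated simple subgroup of a closed amenable subgroup $H$. Either $\Gamma$ embeds in the virtually nilpotent group $H/\LF(H)$, or it lies in $\LF(H)$ and hence in a profinite group. In both cases $\Gamma$ is residually finite, so it is finite.
\end{proof}

\subsection{Isometric actions}

Let now $G$ and $X$ be as in Theorem~\ref{thm:iso}. Point stabilizers are compact. Conversely, each compact subgroup fixes a point, namely the barycenter of the invariant measure on one of its orbits. Let $U$ be a compact open subgroup and $x_0$ be a point fixed by $U$. By the \v{S}varc--Milnor lemma \cite[\S4.C]{CH}, the group $G$ is compactly generated and $g\mapsto g.x_0$ is a quasi-isometry. Thus Theorem~\ref{thm:main} applies, and the map $f:Y\to X$ is now $G$--equivariant. We keep the normalization of Sect.~\ref{sect:prelim} and put $\delta=1/(2M)$.

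Assertions (i) and (iii) below are close in spirit to the discreteness of translation lengths at $0$ proved in \cite[\S3]{Cap}.

\begin{lem}\label{lem:gap}
Let $x\in X$ and $T\subset G$. We have the following:
\begin{itemize}
\item[(i)] If every element of $T$ moves $x$ by at most $\delta$, then $T$ fixes a point at distance at most $1$ from $x$.
\item[(ii)] If $T$ lies in a compact subgroup and every element of $T$ moves $x$ by at most $L$, then $T$ fixes a point at distance at most $3+3L/\delta$ from $x$.
\item[(iii)] If $g\in G$ lies in no compact subgroup, then $d(g^n.x,x)\geq n\delta$ for all $n\geq1$.
\end{itemize}
\end{lem}
\begin{proof}
(i). We may assume that $T$ is symmetric and contains $1$. Choose $y\in Y$ with $d(x,f(y))<1/2$. Then $f(T^M.y)$ lies in the open ball of radius $1$ about $x$, so $|T^M.y|\leq M$. The increasing sequence $(T^j.y)_{j\geq0}$ is therefore constant from $j=M$ on, and $T^M.y$ is a finite orbit of $\langle T\rangle$. The barycenter of the uniform measure on its image is the desired fixed point.

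\medskip\noindent
(ii). Let $p$ be a fixed point of $T$ whose distance $D$ to $x$ exceeds the infimum of such distances by less than $1$. Suppose that $D>3+3L/\delta$. By \eqref{eq:conical}, the elements of $T$ move $\sigma(p,x,3/D)$ by at most $3L/D\leq\delta$. By (i), the set $T$ has a fixed point at distance at most $D-2$ from $x$. This is a contradiction.

\medskip\noindent
(iii). The element $g$ moves the barycenter of $\frac1n\sum_{j=0}^{n-1}\delta_{g^j.x}$ by at most $d(g^n.x,x)/n$. It fixes no point, so (i) gives the result.
\end{proof}

\begin{lem}\label{lem:base}
Let $H<G$ be a closed amenable subgroup and $A\subset H$ be finite. There is a number $C_A$ such that each $k\in\LF(H)$ fixes a point which all elements of $A$ move by at most $C_A$.
\end{lem}
\begin{proof}
We may assume that $A$ is symmetric and contains $1$. In this proof, $C_A$ denotes numbers which may depend on $H$ and $A$, but not on $k$ or $n$. Write $\Lambda=\LF(H)$, and let $\bar A$ be the image of $A$ in $H/\Lambda$. By Theorem~\ref{thm:main}, the group $\langle\bar A\rangle$ has polynomial growth. Hence there are infinitely many $n$ with
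$$|\bar A^{n+1}|\leq(1+C_A/n)\,|\bar A^n|.$$
Choose such an $n$ with $n\geq d(k.x_0,x_0)$. The finite set
$$T=(\Lambda\cap A^{2n+2})\cup\{g\inv kg\mid g\in A^n\}$$
lies in $\Lambda$, hence in a compact subgroup. Its elements move $x_0$ by at most $C_An$. By Lemma~\ref{lem:gap}(ii), it fixes a point $p$ with $d(p,x_0)\leq C_An$.

For $g\in A^{n+1}$, the point $g.p$ depends only on the image of $g$ in $\bar A^{n+1}$. Let $\mu$ be the image of the uniform measure on $\bar A^n$ under the resulting map $\bar A^{n+1}\to X$. The element $k$ fixes $\supp\mu$ pointwise, so it fixes $x=\beta(\mu)$. For $a\in A$, we have $\|a.\mu-\mu\|\leq C_A/n$, and both measures are supported in the set $A^{n+1}.p$, whose diameter is at most $C_An$. Hence $d(a.x,x)\leq W_1(a.\mu,\mu)\leq C_A$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:iso}}]
Let $H<G$ be closed and amenable, and write $\Lambda=\LF(H)$. By Theorem~\ref{thm:main} and its proof, the discrete group $H/\Lambda$ has a torsion-free nilpotent subgroup $Q$ of finite index and finite Hirsch length. An element of $H$ which maps to a non-trivial element of $Q$ lies in no compact subgroup.

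Suppose that $Q$ is not abelian. Then there are $a,b\in H$ with images in $Q$ such that the image of $g=[a,b]$ is non-trivial and central in $Q$. For each $n\geq1$ we have $[a^n,b^n]=g^{n^2}k$ for some $k\in\Lambda$. Let $x$ be given by Lemma~\ref{lem:base} for $A=\{a,b\}$ and $k$. By Lemma~\ref{lem:gap}(iii),
$$n^2\delta\leq d(g^{n^2}.x,x)=d([a^n,b^n].x,x)\leq4nC_A.$$
This fails for large $n$. Hence $Q$ is torsion-free abelian of finite rank $r$.

Choose $A=\{a_1,\dots,a_r\}\subset H$ whose image lies in $Q$ and is a basis of $Q\otimes\Q$. This identifies $Q$ with a subgroup of $\Q^r$. Let $g\in H$ map to a non-zero element $(m_1/n,\dots,m_r/n)$ of $Q$, where $m_i\in\Z$ and $n\geq1$. Then $a_1^{m_1}\cdots a_r^{m_r}=g^nk$ for some $k\in\Lambda$. Lemmas~\ref{lem:gap}(iii) and~\ref{lem:base} give $n\delta\leq C_A\sum_i|m_i|$. Every non-zero element of $Q$ thus has $\ell^1$--norm at least $\delta/C_A$. So $Q$ is discrete in $\R^r$, and $Q\cong\Z^r$.
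\end{proof}

\end{document}
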